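\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times,enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\FN}{\mathrm{FN}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\corr}{\mathrm{corr}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\OR}{\mathrm{OR}}
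\DeclareMathOperator*{\E}{\mathbb{E}}

\title{Learning DNF Formulas Is as Hard as\\ Learning Conjunctions with Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kearns, Schapire and Sellie showed in 1994 that an agnostic learner for conjunctions yields a PAC learner for DNF formulas. We prove a converse, up to an arbitrarily small multiplicative loss in the error. If DNF formulas are PAC learnable in polynomial time from noise-free examples, then for every $\alpha>0$ conjunctions are agnostically learnable to error $(1+\alpha)\opt+\eps$ in time $n^{O(1/\alpha)}\poly(1/\eps)$. The reduction also applies to much slower learners. Improving Valiant's $n^{O(k)}$-time algorithm for $k$-term DNF to $n^{k^{0.99}}$ would give a quasi-polynomial-time agnostic learner for conjunctions at any constant accuracy, and improving it to $n^{o(k/\log k)}$ would give running time $2^{n^{\xi}}$ for every $\xi>0$.

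For one-sided noise we obtain exact equivalences. Reliable learning of conjunctions is polynomially equivalent to PAC learning of DNF, and reliable learning of one halfspace is polynomially equivalent to PAC learning of intersections of halfspaces. The same then holds for learning these classes under arbitrary distribution shift.
\end{abstract}

\section{Introduction}

A conjunction is easy to learn from random examples \cite{Val84}. Two of the oldest problems in learning theory ask what happens when this task is changed slightly. In the first, the labels remain correct but the target is an OR of polynomially many conjunctions, that is, a \emph{DNF formula}. In the second, the learner competes with a single conjunction but the labels are arbitrary. This is \emph{agnostic learning} \cite{KSS94}, and the goal is error close to $\opt$, the error of the best conjunction. Throughout this paper the distribution of examples is arbitrary, and the learner may output any efficiently evaluable hypothesis. The fastest algorithms we know of take time $2^{\widetilde O(n^{1/3})}$ for both problems at constant accuracy \cite{KS04,DKR25}.

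Kearns, Schapire and Sellie \cite{KSS94} showed that the second problem is at least as hard as the first. Some term of a DNF is correlated with its value, so an agnostic learner for conjunctions is a weak learner for DNF, and it can be boosted. This reduction is how hardness results for DNF are transferred to agnostic learning \cite{DS16}. It also works when the noise is one-sided \cite{BB05,KK21}.

To our knowledge, no reduction in the other direction was known, even for one-sided noise. The obstacle is that a PAC learner promises nothing once a single label is wrong, while an agnostic learner must cope with a constant fraction of wrong labels. It was therefore possible that DNF formulas are much easier to learn than noisy conjunctions.

\subsection{Our Main Result}

We give a black-box reduction from agnostic learning of conjunctions to noise-free learning of DNF. A polynomial-time DNF learner yields, for every $\alpha\in(0,1]$, an agnostic learner with
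\[
\text{error }(1+\alpha)\opt+\eps\qquad\text{in time}\qquad n^{O(1/\alpha)}\cdot\poly(1/\eps).
\]
A quasi-polynomial-time DNF learner yields the same error in time $\exp(\poly(\log n/\alpha))\cdot\poly(1/\eps)$ (Theorem~\ref{thm:main}). Together with \cite{KSS94}, this places DNF learning between exact and $(1+\alpha)$-approximate agnostic learning of conjunctions. For comparison, the best approximation ratio we know of in polynomial time is roughly $n^{1/3}$ \cite{ABS10}.

The reduction can be run with very few terms, and this bears on a second old question. Valiant \cite{Val84} learns $k$-term DNF in time $n^{O(k)}$. Membership queries reduce the time to $\poly(n,2^k)$ \cite{BR95} and below \cite{ANPS25}, but from random examples no exponent sublinear in $k$ is known for general $n$ and $k$. We show that the exponent cannot be lowered much without a large advance in agnostic learning (Theorem~\ref{thm:kterm} and Corollary~\ref{cor:kterm}). Unless conjunctions are agnostically learnable to every constant accuracy in time $2^{n^{\xi}}$ for all $\xi>0$, no algorithm learns $k$-term DNF in time
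\[
2^{\poly(k)}\cdot n^{o(k/\log k)} .
\]

The same construction shows that the approximation ratio for conjunctions improves itself. A polynomial-time learner with error $O(\opt)+\eps$ yields one with error $(1+\alpha)\opt+\eps$ for every fixed $\alpha>0$ (Theorem~\ref{thm:self}).

\subsection{One-Sided Noise and Distribution Shift}

In \emph{positive reliable learning} \cite{KKM12}, the learner competes only with concepts that make no false positives. Here our reduction loses nothing. For every class $\calC$, positive reliable learning of $\calC$ is polynomially equivalent to noise-free PAC learning of ORs of $\calC$ (Theorem~\ref{thm:reliable}).

Reliable learning is known to be equivalent to PQ learning \cite{KK21} and to TDS learning \cite{KPSV26}, two models of learning under distribution shift. In all three models, conjunctions were known to be at least as hard as DNF, and halfspaces at least as hard as intersections of halfspaces. We conclude that these lower bounds are equivalences (Corollary~\ref{cor:shift}).

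\subsection{Technical Overview}

\paragraph{Removing the Noise.}
By boosting, it is enough to tell apart two distributions $P_0$ and $P_1$ with inverse-polynomial advantage, given that some unknown conjunction $c$ is false noticeably more often under $P_0$. We draw a bit $b$, fill a \emph{bag} with independent samples from $P_b$, and present the bag to the DNF learner as one example with label $b$. Suppose some DNF, which may depend on $c$, computes $b$ from the bag so accurately that the learner never sees a wrong label. Then the learner returns a test that distinguishes bags, and a hybrid argument turns it into a test for single samples.

The difficulty is that this requirement is circular. A learner for DNFs of size $S$ may draw $S^C$ examples, where the constant $C$ is not ours to choose. So the DNF must err with probability below $S^{-C}$. The natural candidate is an OR of $k$ terms, each asserting that $c$ holds on $s$ samples. Write $p_b=\Pr_{P_b}[c=1]$. We need $k\approx p_1^{-s}$ terms to accept bags from $P_1$, and we then accept bags from $P_0$ with probability about $(p_0/p_1)^s$. This is below $k^{-C}$ only if
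\[
\frac{\log p_0}{\log p_1}\ \ge\ C+1 .
\]
Increasing $s$ does not change this ratio.

We raise the ratio by inserting a layer of ORs of fan-in $r$ below the terms. This raises the probabilities of being false to the $r$-th power, so a factor $1+\alpha$ between them becomes $(1+\alpha)^r$. The extra layer does not cost any depth: an OR of $r$ conjunctions is a conjunction of $r$-literal clauses, and the reduction can compute all $n^{O(r)}$ such clauses without knowing $c$. Moreover, an AND of any number of these conjunctions is a conjunction over the same number of features. We can thus fix $r=O((\log C)/\alpha)$ first, and then take $s$ so large that the error falls below $S^{-C}$.

\paragraph{Using Few Terms.}
A larger $r$ makes each term reliable by itself. A term then fails on $P_1$ with probability roughly $e^{-\Omega(\alpha r)}$, so all $k$ terms fail with probability $e^{-\Omega(\alpha rk)}$. A learner whose running time has exponent $t$ draws $n^{O(rt)}$ examples. The parameter $r$ cancels, and the reduction works as soon as $k/t$ exceeds a constant times $(\log n)/\alpha$.

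\subsection{Related Work}

\paragraph{Hardness of Learning DNF}
Daniely and Shalev-Shwartz \cite{DS16} proved hardness of learning DNF from an assumption on random $K$-SAT. Daniely and Vardi \cite{DV21} ruled out polynomial time for $\omega(1)$ terms using local pseudorandom generators. Vardi \cite{Var26} recently proved hardness from subexponential LWE, with an exponent at most logarithmic in the number of terms. Under these assumptions there is no polynomial-time DNF learner, so the polynomial-time form of our theorem should be read as a comparison of two hard problems. We know of no result that rules out a quasi-polynomial-time learner for DNF, or an $n^{k^{0.99}}$-time learner for $k$-term DNF.

\paragraph{Amplification}
Amplifying a bias with alternating ANDs and ORs goes back to Ajtai \cite{Ajt83}, Ajtai and Ben-Or \cite{AB84}, and Valiant \cite{Val84b}. Expanding an OR of conjunctions into clauses is the basis of the $k$-term algorithm of \cite{Val84}. Packing many constraints into one example to reduce the rate of wrong labels appears in \cite{DS16,Dan16}. Our contribution is to combine these devices so that the result has depth two and its error is smaller than any prescribed power of its size.

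\paragraph{Learners as Distinguishers}
Using a learner to tell two distributions apart is standard in cryptographic hardness proofs \cite{KV94}. A hybrid argument followed by boosting is used by Vadhan \cite{Vad17} and by Kothari and Livni \cite{KL18} to obtain learners from refutation algorithms. Klivans, Patel, Stavropoulos and Vasilyan \cite{KPSV26} use it to obtain PQ learners from TDS learners, and our Lemma~\ref{lem:hybrid} is a version of their single-sample step. Our booster is the potential-based agnostic booster of Kalai and Kanade \cite{KK09} and Feldman \cite{Fel10}, with an analysis that tracks the two kinds of error separately.

\paragraph{Reliable and Multiple-Instance Learning}
Learning an OR of one concept over a bag of instances is called multiple-instance learning. Sabato and Tishby \cite{ST12} reduced it to learning with one-sided error. The reductions from DNF in \cite{BB05,KK21} go in the same direction. Theorem~\ref{thm:reliable} supplies the reverse direction.

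\section{Preliminaries}

\paragraph{Notation}
Labels are in $\zo$. For a distribution $\calD$ on $\calX\times\zo$ and $h:\calX\to\zo$, let
\[
\FP(h)=\Pr_{\calD}[h(x)=1,\ y=0],\qquad \FN(h)=\Pr_{\calD}[h(x)=0,\ y=1],
\]
and $\err(h)=\FP(h)+\FN(h)$. A conjunction on $\zo^n$ is the AND of a set of literals, possibly empty or contradictory. We assume $n\ge2$. We write $\calX_\bot=\calX\cup\{\bot\}$, where $\bot$ is a dummy symbol.

A time bound for a learner also bounds the time needed to evaluate its hypothesis. Time bounds are efficiently computable, so by using a clock we may assume that they hold on all inputs, including wrongly labeled ones.

\subsection{Learning Models}

\begin{definition}[PAC Learning \cite{Val84}]
An algorithm \emph{learns} a class $\mathcal F$ if, for every $f\in\mathcal F$ and every distribution $Q$, given examples $(z,f(z))$ with $z\sim Q$, it outputs with probability at least $9/10$ a hypothesis $H$ with $\Pr_Q[H(z)\ne f(z)]\le1/10$.
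\end{definition}

Fixing the accuracy and confidence only weakens the assumptions of our theorems.

\begin{definition}[Approximate Agnostic Learning]\label{def:agnostic}
Let $\alpha\in(0,1]$. A \emph{$(1+\alpha)$-approximate agnostic learner for conjunctions} is given $\eps,\delta\in(0,1/2)$ and samples from any distribution $\calD$ on $\zo^n\times\zo$. With probability at least $1-\delta$ it outputs $h$ such that, for every conjunction $c$,
\[
\err(h)\le \FP(c)+(1+\alpha)\FN(c)+\eps .
\]
\end{definition}

This is slightly stronger than $\err(h)\le(1+\alpha)\opt+\eps$, where $\opt=\min_c\err(c)$. Taking $\alpha=\eps$ gives error $\opt+2\eps$. Complementing the labels gives the corresponding results for disjunctions.

\begin{definition}[Positive Reliable Learning \cite{KKM12}]
Let $\calC$ contain the constant functions. A \emph{positive reliable learner} for $\calC$ is given $\eps,\delta\in(0,1/2)$ and samples from any distribution on $\calX\times\zo$. With probability at least $1-\delta$ it outputs $h$ such that $\FP(h)\le\eps$, and $\FN(h)\le\FN(c)+\eps$ for every $c\in\calC$ with $\FP(c)=0$.
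\end{definition}

\section{A Reduction from Agnostic Learning to DNF Learning}

\subsection{Getting a Distinguisher from a Noise-Free Learner}

Let $P_0,P_1$ be distributions on $\calX_\bot$. The \emph{advantage} of a function $g:\calX_\bot\to[0,1]$ is
\[
\adv(g)=\E_{P_1}[g]-\E_{P_0}[g].
\]

\begin{definition}[Weak Distinguisher]
A \emph{promise} is a set $\Pi$ of pairs $(P_0,P_1)$. A \emph{$(\gamma,W)$-distinguisher} for $\Pi$ is an algorithm that, given samples from any pair, runs in time $W$ and returns a list of functions $\calX_\bot\to[0,1]$, each evaluable in time $W$. If the pair is in $\Pi$, then with probability at least $1/2$ some function in the list has advantage at least $\gamma$.
\end{definition}

We first pass from a test on bags to a test on single samples.

\begin{lemma}[Hybrid Argument]\label{lem:hybrid}
Suppose that $G:\calX_\bot^M\to\zo$ satisfies $\E_{P_1^M}[G]-\E_{P_0^M}[G]\ge\Delta>0$. From $O(M^3/\Delta^2)$ samples we can construct a function $g$, evaluable with $O(M^2/\Delta^2)$ calls to $G$, such that $\adv(g)\ge\Delta/(2M)$ with probability at least $9/10$.
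\end{lemma}

\begin{proof}
Choose $i\in[M]$ uniformly. Draw $z_1,\dots,z_{i-1}$ from $P_1$ and $z_{i+1},\dots,z_M$ from $P_0$, and set
\[
g'(x)=G(z_1,\dots,z_{i-1},x,z_{i+1},\dots,z_M).
\]
Let $e_i$ be the mean of $G$ under $P_1^{i}\times P_0^{M-i}$. Given $i$, the expectation of $\adv(g')$ is $e_i-e_{i-1}$. Hence $\E[\adv(g')]=(e_M-e_0)/M\ge\Delta/M$.

Let $g$ be the average of $K=\lceil40M^2/\Delta^2\rceil$ independent copies of $g'$. Since $|\adv(g')|\le1$, the variance of $\adv(g)$ is at most $1/K$. Chebyshev's inequality finishes the proof.
\end{proof}

A learner supplies the test on bags whenever some concept predicts the source of a bag accurately enough.

\begin{lemma}\label{lem:learner}
Let $\calA$ learn a class $\mathcal F$ over a domain $Z$ in time $T$, and let $\Phi:\calX_\bot^M\to Z$ be a known map. Suppose that some $f\in\mathcal F$ satisfies
\[
\Pr_{B\sim P_b^M}[f(\Phi(B))\ne b]\le\frac1{100\,T}\qquad\text{for }b=0,1 .
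\]
Then with $\poly(T,M)$ time and calls to $\Phi$ we can construct a function $g$, evaluable at the same cost, such that $\adv(g)\ge1/(3M)$ with probability at least $4/5$.
\end{lemma}

\begin{proof}
Run $\calA$ on examples $(\Phi(B),b)$, where $b$ is a uniform bit and $B\sim P_b^M$. It draws at most $T$ examples. With probability at least $0.99$ all of them equal $(\Phi(B),f(\Phi(B)))$. So with probability at least $0.89$ its hypothesis $H$ satisfies $\Pr[H(\Phi(B))\ne f(\Phi(B))]\le0.1$, and therefore $\Pr[H(\Phi(B))\ne b]\le0.11$.

In that case $G=H\circ\Phi$ has $\E_{P_1^M}[G]-\E_{P_0^M}[G]\ge1-2(0.11)>3/4$. Apply Lemma~\ref{lem:hybrid} with $\Delta=3/4$. The overall success probability is at least $0.89\cdot0.9>4/5$.
\end{proof}

\subsection{Amplifying the Gap with a Single Conjunction}

In this subsection $\calX=\zo^n$, and we extend every conjunction by $c(\bot)=1$.

\begin{definition}[Gap Promise]
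A pair $(P_0,P_1)$ belongs to $\Pi_{\alpha,\tau}$ if there is a conjunction $c$ for which the probabilities $q_b=\Pr_{P_b}[c=0]$ satisfy $q_0\ge(1+\alpha)q_1+\tau$.
\end{definition}

Fix positive integers $s,r,a$. A \emph{block} is an array $B=(x_{ij\ell})$ of points of $\calX_\bot$, indexed by $i\in[s]$, $j\in[r]$ and $\ell\in[a]$. For a conjunction $c$, define
\[
\Gamma_c(B)=\bigwedge_{i\in[s]}\ \bigvee_{j\in[r]}\ \bigwedge_{\ell\in[a]}c(x_{ij\ell}).
\]
This test is a conjunction of features whose number does not depend on $s$ or $a$.

\begin{lemma}\label{lem:features}
There is a map $\phi$ from blocks to $\zo^{(2n)^r}$, computable in time $\poly((2n)^r,s,a)$, such that for every conjunction $c$ the function $\Gamma_c(B)$ is a monotone conjunction of coordinates of $\phi(B)$.
\end{lemma}

\begin{proof}
Let $\lambda_1,\dots,\lambda_{2n}$ be the literals, with $\lambda_u(\bot)=1$. Write $c=\bigwedge_{u\in J}\lambda_u$, which also holds at $\bot$. For $v\in[2n]^r$ put
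\[
\phi_v(B)=\bigwedge_{i\in[s]}\ \bigvee_{j\in[r]}\ \bigwedge_{\ell\in[a]}\lambda_{v_j}(x_{ij\ell}).
\]
Let $y_{iju}=\bigwedge_\ell\lambda_u(x_{ij\ell})$. By the distributive law,
\[
\Gamma_c(B)=\bigwedge_i\bigvee_j\bigwedge_{u\in J}y_{iju}
=\bigwedge_i\bigwedge_{v\in J^r}\bigvee_j y_{ijv_j}
=\bigwedge_{v\in J^r}\phi_v(B).\qedhere
\]
\end{proof}

We write $\Pr_b$ for probability over independent samples from $P_b$.

\begin{lemma}[Amplification]\label{lem:amplify}
Let $\alpha,\tau\in(0,1]$, let $r\ge1$ be an integer, let $L\ge1$, and put $\rho=e^{\alpha r/3}$. Suppose that $\rho\ge2$ and that $c$ witnesses $(P_0,P_1)\in\Pi_{\alpha,\tau}$. There are powers of two $a\le1/\tau$ and $s\le2L\,5^r$ such that
\[
\Pr\nolimits_0[\Gamma_c=1]\le e^{-L},\qquad
\Pr\nolimits_1[\Gamma_c=0]\le\frac{2L}{\rho},\qquad
\Pr\nolimits_1[\Gamma_c=1]\ge e^{-4L/\rho}.
\]
\end{lemma}

\begin{proof}
We analyze the three layers from the inside out.

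Let $a$ be the least power of two with $aq_0\ge1/4$. Either $a=1$ or $aq_0<1/2$. In both cases $a\le1/\tau$ and $(a-1)q_0\le1/2$. An innermost AND is false with probability $v_b=1-(1-q_b)^a$. We have $v_0\ge1-e^{-1/4}\ge1/5$ and $v_1\le aq_1$. On $[q_1,q_0]$, the derivative of $1-(1-q)^a$ is at least $a(1-(a-1)q_0)\ge a/2$. Hence
\[
v_0-v_1\ge\frac a2(q_0-q_1)\ge\frac{\alpha}{2}\,aq_1\ge\frac\alpha2\,v_1 .
\]
Since $1+\alpha/2\ge e^{\alpha/3}$ on $[0,1]$, this gives $v_0\ge e^{\alpha/3}v_1$.

A middle OR is false with probability $u_b=v_b^r$. Thus $u_0\ge5^{-r}$ and $u_1\le u_0/\rho\le1/2$.

Let $s$ be the least power of two with $su_0\ge L$. Since $u_0\le1\le L$, we have $su_0\le2L$. It follows that $s\le2L\,5^r$ and $su_1\le2L/\rho$. Finally, $\Pr_b[\Gamma_c=1]=(1-u_b)^s$. The three bounds follow from $(1-u_0)^s\le e^{-su_0}$, from $1-(1-u_1)^s\le su_1$, and from $(1-u_1)^s\ge e^{-2su_1}$, which holds because $u_1\le1/2$.
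\end{proof}

\subsection{Boosting the Distinguisher to Obtain an Agnostic Learner}

We can now state our main results.

\begin{theorem}[Agnostic Learning via DNF Learning]\label{thm:main}
Suppose that DNF formulas with $N$ variables and at most $N$ terms are learnable in time $T(N)$. Let $\alpha\in(0,1]$. Then conjunctions have a $(1+\alpha)$-approximate agnostic learner with the following running time.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $T(N)\le N^C$, the time is $n^{O(1/\alpha)}\cdot\poly(1/\eps,\log(1/\delta))$.
\item If $T(N)\le\exp((\ln N)^C)$, the time is $\exp\big(O((\log n/\alpha)^{2C})\big)\cdot\poly(1/\eps,\log(1/\delta))$.
\end{enumerate}
Here $C\ge1$ is a constant, and the constants in $O(\cdot)$ depend only on $C$.
\end{theorem}

\begin{theorem}[Few Terms]\label{thm:kterm}
Suppose that, for all $N$, $k$-term DNF formulas on $N$ variables are learnable in time $F\cdot N^{t}$, where $F=F(k)\ge1$ and $t=t(k)\ge1$. Let $\alpha\in(0,1]$, and suppose that
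\[
\frac kt\ \ge\ \frac{12\ln(2n)}{\alpha}.
\]
Then conjunctions on $n$ variables have a $(1+\alpha)$-approximate agnostic learner that runs in time $\poly(F,k^k,1/\eps,\log(1/\delta))$.
\end{theorem}

\begin{remark}
Both theorems call the DNF learner only on monotone read-once targets. The hypothesis of the agnostic learner is a threshold of averages of the DNF learner's hypotheses, evaluated with all but one position of the bag fixed, together with simple correction terms. In particular, it is not a conjunction.
\end{remark}

\paragraph{Algorithm Idea}
The booster maintains a real-valued score and gives full weight to the examples that the score misclassifies. The weighted negative and positive examples define the two distributions passed to the distinguisher. Any function with positive advantage lowers a potential. When no such function is found, the two distributions must violate the promise, and this will imply the error bound.

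\paragraph{Algorithm Description}
We allow costs $\kappa_0,\kappa_1\in(0,1]$ for the two kinds of error. They equal $1$ except in Section~\ref{sec:reliable}. Write $\sigma=2y-1$, and let $w(z)=\min\{1,\max\{0,1-z\}\}$. For a score $S:\calX\to\mathbb R$ define
\[
h_S(x)=\one[S(x)\ge0],\qquad \omega(x,y)=\kappa_y\,w(\sigma S(x)).
\]
For $g:\calX\to\mathbb R$ and $b\in\zo$ define
\[
\mu_b(g)=\E_\calD\big[\omega(x,y)\,\one[y=b]\,g(x)\big],\qquad \corr(g)=\mu_1(g)-\mu_0(g).
\]
To sample from $P^S_b$, draw $(x,y)\sim\calD$, output $x$ with probability $\omega(x,y)\one[y=b]$, and output $\bot$ otherwise. If $g(\bot)=0$, then $\E_{P^S_b}[g]=\mu_b(g)$. Consequently, for the pair $(P_0^S,P_1^S)$ and any $g:\calX_\bot\to[0,1]$,
\begin{equation}\label{eq:adv}
\adv(g)=\corr(g-g(\bot)).
\end{equation}

\begin{algorithm}[ht]
\caption{\textsc{Boost}, given a $(\gamma,W)$-distinguisher for a promise $\Pi$}\label{alg:boost}
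\begin{algorithmic}[1]
\State $S\gets0$ and $R\gets\lfloor4/\gamma^2\rfloor+1$
\For{at most $R$ rounds}
\State Run the distinguisher $\lceil\log_2(2R/\delta)\rceil$ times on $(P_0^S,P_1^S)$
\State Let $\mathcal G$ consist of $-h_S$, $1-h_S$, and $g-g(\bot)$ for every function $g$ returned
\State Estimate $\corr(g)$ for all $g\in\mathcal G$ to within $\gamma/4$, with total failure probability $\delta/(2R)$
\If{some $g\in\mathcal G$ has estimate at least $3\gamma/4$}
\State $S\gets S+(\gamma/2)\,g$
\Else
\State \Return $S$
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:boost}
Algorithm~\ref{alg:boost} runs in time $\poly(W,1/\gamma,\log(1/\delta))$. With probability at least $1-\delta$ it returns a score $S$ such that
\[
(P_0^S,P_1^S)\notin\Pi,\qquad\corr(-h_S)\le\gamma,\qquad\corr(1-h_S)\le\gamma .
\]
\end{lemma}

\begin{proof}
The score can be evaluated by replaying the updates in order, since each update is a stored function of $x$ or a function of the running score. All functions in $\mathcal G$ take values in $[-1,1]$, so Hoeffding's inequality gives the required estimates from polynomially many fresh examples. This proves the time bound.

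With probability at least $1-\delta$, all estimates are accurate and the distinguisher succeeds at least once in every round whose pair lies in $\Pi$. Assume this event.

Let $\psi(z)=\int_z^\infty w$ and $\Psi(S)=\E[\kappa_y\psi(\sigma S(x))]$. Then $\Psi\ge0$ and $\Psi(0)\le1/2$. The derivative $\psi'=-w$ is $1$-Lipschitz, and every update has $\corr(g)\ge\gamma/2$. Therefore
\[
\Psi\big(S+\tfrac\gamma2g\big)\le\Psi(S)-\tfrac\gamma2\,\corr(g)+\tfrac{\gamma^2}8\le\Psi(S)-\tfrac{\gamma^2}8 .
\]
So there are at most $4/\gamma^2$ updates, and the algorithm returns a score. At that point every $g\in\mathcal G$ has $\corr(g)<\gamma$. This gives the two inequalities. By \eqref{eq:adv}, it also shows that the pair is not in $\Pi$.
\end{proof}

The next inequality compares the booster's hypothesis with an arbitrary competitor.

\begin{lemma}\label{lem:compare}
Let $h=h_S$. For every $c:\calX\to\zo$ and $\alpha\ge0$,
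\[
\kappa_0\FP(h)+\kappa_1\FN(h)\ \le\ \kappa_0\FP(c)+(1+\alpha)\kappa_1\FN(c)+\corr(c-h)-\alpha\,\mu_1(1-c).
\]
\end{lemma}

\begin{proof}
For every $(x,y)$ we have $\one[h(x)\ne y]-\one[c(x)\ne y]=\sigma\,(c(x)-h(x))$. If this quantity is $1$, then $h$ errs, so $\sigma S(x)\le0$ and $\omega=\kappa_y$. If it is $-1$, we use $\omega\le\kappa_y$. In all cases,
\[
\kappa_y\big(\one[h\ne y]-\one[c\ne y]\big)\le\omega\,\sigma\,(c-h).
\]
Take expectations, and add the inequality $0\le\alpha(\kappa_1\FN(c)-\mu_1(1-c))$.
\end{proof}

\begin{lemma}\label{lem:agnostic}
A $(\gamma,W)$-distinguisher for $\Pi_{\alpha,\eps/2}$ with $\gamma\le\eps/2$ yields the guarantee of Definition~\ref{def:agnostic} in time $\poly(W,1/\gamma,\log(1/\delta))$.
\end{lemma}

\begin{proof}
Run Algorithm~\ref{alg:boost} with $\kappa_0=\kappa_1=1$, and output $h=h_S$. Fix a conjunction $c$. Since $c(\bot)=1$, we have $q_b:=\Pr_{P_b^S}[c=0]=\mu_b(1-c)$. Write $c-h=(1-h)-(1-c)$. By Lemma~\ref{lem:boost},
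\[
\corr(c-h)-\alpha\mu_1(1-c)=\corr(1-h)+q_0-(1+\alpha)q_1\le\gamma+\eps/2\le\eps .
\]
Now apply Lemma~\ref{lem:compare}.
\end{proof}

We combine these lemmas in a statement with free parameters, from which both theorems follow.

\begin{proposition}\label{prop:general}
Let $k,r\ge1$ be integers and let $L\ge1$. Put $\rho=e^{\alpha r/3}$ and $N=k(2n)^r$. Suppose that $k$-term DNF formulas on $N$ variables are learnable in time $T$, and that
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\rho\ge2$ and $100\,kT\le e^L$;
\item $(2L/\rho)^k\le e^{-L}$ or $k\ge Le^{4L/\rho}$.
\end{enumerate}
Then conjunctions on $n$ variables have a $(1+\alpha)$-approximate agnostic learner that runs in time $\poly(T,N,L,1/\eps,\log(1/\delta))$.
\end{proposition}

\begin{proof}
Let $\tau=\eps/2$. We build a distinguisher for $\Pi_{\alpha,\tau}$. Suppose that $c$ witnesses the promise, and let $a,s$ be given by Lemma~\ref{lem:amplify}. A bag consists of $k$ blocks $B_1,\dots,B_k$, so it has $M=ksra$ positions. Set
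\[
\Phi(B_1,\dots,B_k)=(\phi(B_1),\dots,\phi(B_k))\in\zo^N .
\]
By Lemma~\ref{lem:features} there is a $k$-term DNF $f$ with $f\circ\Phi=\bigvee_{m\in[k]}\Gamma_c(B_m)$. A union bound gives $\Pr_0[f\circ\Phi=1]\le ke^{-L}$. The blocks are independent, so by (ii),
\[
\Pr\nolimits_1[f\circ\Phi=0]\le\min\Big\{(2L/\rho)^k,\ \exp\big(-ke^{-4L/\rho}\big)\Big\}\le e^{-L}.
\]
By (i), both probabilities are at most $1/(100T)$. Lemma~\ref{lem:learner} then produces a function with advantage at least $1/(3M)$, with probability at least $4/5$.

The values $a$ and $s$ are unknown, so the distinguisher tries all powers of two $a\le1/\tau$ and $s\le2L\,5^r$ and lists all the resulting functions. In every trial $M\le M^*:=2kLr5^r/\tau$. Since $r\le N$ and $5^r\le N^3$, we have $M^*=\poly(N,L,1/\eps)$. We thus have a $(\gamma,W)$-distinguisher with $\gamma=1/(3M^*)\le\eps/2$ and $W=\poly(T,N,L,1/\eps)$. Apply Lemma~\ref{lem:agnostic}.
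\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In both parts $C'$ is a sufficiently large constant depending only on $C$. Since $k\le N$, the learner applies with $T=T(N)$.

(a) Let $\rho_0=16(C+1)$ and choose
\[
r=\lceil(3/\alpha)\ln\rho_0\rceil,\qquad L=C'r\ln(2n),\qquad k=\lceil Le^{4L/\rho_0}\rceil .
\]
Then $\rho\ge\rho_0$, so the second alternative in (ii) holds. Also $k\le2Le^{L/(4(C+1))}$, and hence
\[
100\,kT\le100\,k^{C+1}(2n)^{rC}\le100\,(2L)^{C+1}\cdot e^{L/4}\cdot e^{CL/C'}\le e^L
\]
when $C'$ is large. This is (i). Finally, $T$, $N$ and $L$ are all at most $e^{O(L)}=n^{O(1/\alpha)}$.

(b) Let $\Lambda=\ln(2n)/\alpha\ge1$ and choose
\[
L=(C'\Lambda)^{2C},\qquad k=\lceil L\rceil,\qquad r=\lceil(3/\alpha)\ln(2eL)\rceil .
\]
Then $2L/\rho\le1/e$, so the first alternative in (ii) holds. We have $\ln N=\ln k+r\ln(2n)\le5\Lambda\ln(2eL)$ and $\Lambda^C\le\sqrt L$. Therefore
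\[
\ln(100\,kT)\le\ln(200L)+(5\ln(2eL))^C\sqrt L\le L
\]
when $C'$ is large. This is (i). Again $T$, $N$ and $L$ are at most $e^{O(L)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kterm}]
Choose
\[
r=\Big\lceil\frac{12}\alpha\Big(\ln(2k)+\frac{\ln(100F)}k\Big)\Big\rceil,\qquad T=FN^t,\qquad L=\ln(100\,kT),
\]
where $N=k(2n)^r$. Condition (i) holds by construction. The assumption on $k/t$ gives $t\ln(2n)\le\alpha k/12$, and in particular $t\le k/8$. Hence
\[
\frac Lk=\frac{\ln(100F)+(1+t)\ln k+tr\ln(2n)}{k}\le\frac{\ln(100F)}k+\frac{\ln k}4+\frac{\alpha r}{12}.
\]
Since $\ln(2L)=\ln(2k)+\ln(L/k)\le\ln(2k)+L/k$, we obtain
\[
\ln(2L)+\frac Lk\le\frac32\ln(2k)+\frac{2\ln(100F)}k+\frac{\alpha r}6\le\frac{\alpha r}3=\ln\rho .
\]
This says that $(2L/\rho)^k\le e^{-L}$, so (ii) holds. The bound on $L/k$ and the choice of $r$ also give $L=O(k\ln k+\ln F)$. As $N\le T\le e^L$, Proposition~\ref{prop:general} gives the stated running time.
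\end{proof}

\begin{corollary}\label{cor:kterm}
Suppose that $k$-term DNF formulas on $N$ variables are learnable in time $2^{\poly(k)}N^{t(k)}$ for all $k$ and $N$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $t(k)\le k^{1-\beta}$ for a constant $\beta\in(0,1]$, then conjunctions are agnostically learnable to error $\opt+\eps$ in time $\exp(\poly(\log n/\eps))$.
\item If $t(k)=o(k/\log k)$, then for all constants $\eps,\xi>0$ conjunctions are agnostically learnable to error $\opt+\eps$ in time $O(2^{n^{\xi}})$.
\end{enumerate}
In both cases the failure probability is any fixed constant.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:kterm} with both $\alpha$ and the additive error equal to $\eps/2$. The running time is $\exp(\poly(k))\poly(1/\eps)$. For (a), take $k=\lceil(12\ln(2n)/\alpha)^{1/\beta}\rceil$. For (b), take $k=\lceil n^{\theta}\rceil$ for a sufficiently small constant $\theta>0$. Then $k/t(k)=\omega(\log n)$, so the theorem applies for all large $n$.
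\end{proof}

\section{Learning with One-Sided Noise}\label{sec:reliable}

With one-sided noise, bags from $P_0$ are never accepted by mistake, and the middle layer of ORs is unnecessary. The reduction then works for every concept class.

In this section $\calC$ is a class over a domain $\calX=\calX_n$ whose points have size $\poly(n)$, and $\calC$ contains the constant functions. We now extend concepts by $c(\bot)=0$. Let $\OR_k(\calC)$ be the class of functions
\[
(x_1,\dots,x_k)\in\calX_\bot^k\ \longmapsto\ c_1(x_1)\vee\dots\vee c_k(x_k),\qquad c_1,\dots,c_k\in\calC .
\]

\begin{theorem}\label{thm:reliable}
The following are equivalent.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\calC$ has a positive reliable learner that runs in time $\poly(n,1/\eps,1/\delta)$.
\item $\OR_k(\calC)$ is learnable in time $\poly(n,k)$.
\item The subclass of $\OR_k(\calC)$ with $c_1=\dots=c_k$ is learnable in time $\poly(n,k)$.
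\end{enumerate}
\end{theorem}

The new implication is (c)$\Rightarrow$(a). The implication (a)$\Rightarrow$(b) is essentially known \cite{ST12,KK21}, and we include a short proof.

\begin{proof}
Clearly (b) implies (c).

\emph{(c)$\Rightarrow$(a).} Let $\tau=\eps^2/8$. Let $\Pi$ be the promise that some $c\in\calC$ has $\Pr_{P_0}[c=1]=0$ and $\Pr_{P_1}[c=1]\ge\tau$. Let $T(n,k)$ be the learner's time bound. As $T$ is a polynomial, there is $k=O(\tau^{-1}\log(n/\tau))$ with $e^{-\tau k}\le1/(100\,T(n,k))$.

Under the promise, the function $\bigvee_{i\in[k]}c(x_i)$ is almost surely $0$ on $P_0^k$, and it is $0$ with probability at most $e^{-\tau k}$ on $P_1^k$. Lemma~\ref{lem:learner}, with $\Phi$ the identity, gives a polynomial-time distinguisher for $\Pi$ with $\gamma=\min\{1/(3k),\tau\}$.

Run Algorithm~\ref{alg:boost} with $\kappa_0=1$ and $\kappa_1=\eps/2$, and output $h=h_S$. Let $c\in\calC$ have $\FP(c)=0$, so that $\mu_0(c)=0$. The final pair violates $\Pi$, so $\mu_1(c)<\tau$. Hence
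\[
\corr(c-h)=\mu_1(c)+\corr(-h)\le2\tau .
\]
Lemma~\ref{lem:compare} with $\alpha=0$ now gives
\[
\FP(h)+\frac\eps2\FN(h)\le\frac\eps2\FN(c)+\frac{\eps^2}4 .
\]
Thus $\FN(h)\le\FN(c)+\eps/2$ and $\FP(h)\le\eps/2+\eps^2/4\le\eps$. The last bound always applies, because we may take $c\equiv0$.

\emph{(a)$\Rightarrow$(b).} We boost over the domain $\calX_\bot^k$, treating the booster's dummy symbol as a bag whose entries are all $\bot$. Let $f=\bigvee_ic_i(x_i)$ be the target and let $\tau=1/20$. Let $\Pi$ be the promise that $\Pr_{P_0}[f=1]=0$ and $\Pr_{P_1}[f=1]\ge\tau$. Under the promise, some $i$ has $\Pr_{P_1}[c_i(x_i)=1]\ge\tau':=\tau/k$.

For this $i$, draw a uniform bit $b$ and a bag from $P_b$. Let $\calD_i$ be the law of $(x_i,b)$ conditioned on $x_i\ne\bot$. The conditioning event has probability $p\ge\tau'/2$, so $\calD_i$ can be sampled by rejection. Under $\calD_i$ we have $\FP(c_i)=0$. The reliable learner, run with accuracy $\tau'/8$, therefore returns $h'$ with
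\[
\Pr_{\calD_i}[h'=1,y=1]-\Pr_{\calD_i}[h'=1,y=0]\ \ge\ \Pr_{\calD_i}[c_i=1,y=1]-\tau'/4 .
\]
Set $g(x_1,\dots,x_k)=h'(x_i)$, with $h'(\bot)=0$. Multiplying the inequality by $2p\le2$ shows that $\adv(g)\ge\tau'-\tau'/2$.

Trying every $i$, with a clock on the rejection sampling, gives a polynomial-time distinguisher for $\Pi$ with $\gamma=\tau'/2$. Run Algorithm~\ref{alg:boost} with unit costs and $\delta=1/10$. Since $\mu_0(f)=0$, Lemmas~\ref{lem:boost} and~\ref{lem:compare} with $c=f$ and $\alpha=0$ give $\err(h_S)\le\tau+\gamma\le1/10$.
\end{proof}

\subsection{Consequences for Distribution Shift}

In the next two models the learner receives samples from a training distribution, labeled by some $c\in\calC$, and unlabeled samples from an arbitrary test distribution. A \emph{PQ learner} \cite{GKKM20} outputs a classifier that may abstain. It must abstain with probability at most $\eps$ on the training distribution, and give a wrong label with probability at most $\eps$ on the test distribution. A \emph{TDS learner} \cite{KSV24} either rejects or outputs a classifier with test error at most $\eps$, and it must not reject when the two distributions are equal. Each guarantee may fail with probability $\delta$. We use the following results, in which learnability means time $\poly(n,1/\eps,1/\delta)$.

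\begin{itemize}
\item Kalai and Kanade \cite{KK21}: a class $\calC$ containing the constants is PQ learnable if and only if both $\calC$ and $\{1-c:c\in\calC\}$ are positive reliably learnable.
\item Klivans, Patel, Stavropoulos and Vasilyan \cite{KPSV26}: $\calC$ is TDS learnable for arbitrary training distributions if and only if it is PQ learnable. Their PQ classifier is randomized. Running their algorithm with accuracy $O(\eps\delta)$ and fixing the classifier's coins gives a deterministic one, by Markov's inequality.
\end{itemize}

Below, halfspaces in $\mathbb R^n$ may be open or closed, and arithmetic on real numbers has unit cost.

\begin{corollary}\label{cor:shift}
For conjunctions, polynomial-time positive reliable learning, PQ learning and TDS learning are each possible if and only if $k$-term DNF formulas on $n$ variables are learnable in time $\poly(n,k)$.

For halfspaces, each of the three is possible if and only if intersections of $k$ halfspaces in $\mathbb R^n$ are learnable in time $\poly(n,k)$.
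\end{corollary}

\begin{proof}
For either class, a union of $k$ concepts evaluated at $x$ is a member of $\OR_k(\calC)$ evaluated at $(x,\dots,x)$. Conversely, a member of $\OR_k(\calC)$ is a union of $k$ concepts in dimension $O(kn)$, under the following encodings.

For conjunctions, encode $x$ as $(x,1)$ and $\bot$ as the zero vector, and add the last coordinate to each conjunction. For halfspaces, encode $x$ as $(x,1,0)$ and $\bot$ as $(0,0,1)$. Replace the affine form $\langle w,x\rangle-\theta$ by the linear form with coefficients $(w,-\theta,-1)$, which is negative at $\bot$. Unions of halfspaces are the complements of intersections of halfspaces. Theorem~\ref{thm:reliable} therefore gives both claims about positive reliable learning.

By the two results cited above, it remains to consider the complementary classes. Halfspaces are closed under complement. Disjunctions are positive reliably learnable by the usual elimination algorithm, which outputs the OR of all literals that are false on every sampled negative example. Almost surely this OR contains all literals of every disjunction $c$ with $\FP(c)=0$, so its false negative rate is at most $\FN(c)$. After $O((n/\eps)\log(n/\delta))$ examples, with probability $1-\delta$ every surviving literal has false positive rate at most $\eps/(2n)$.
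\end{proof}

\section*{Discussion}

For one-sided noise, conjunctions and DNF formulas are equivalent. For two-sided noise our converse is not exact: error $\opt+\eps$ costs time $n^{O(1/\eps)}$, while the reduction of \cite{KSS94} needs time polynomial in $1/\eps$. We do not know whether a DNF learner gives such an algorithm. Our approach distinguishes two biases with a constant-depth circuit, and such circuits need superpolynomial size when the gap is inverse-polynomial \cite{SV10}. An exact converse would therefore seem to need a different idea.

The lower bound for $k$-term DNF is conditional on the hardness of agnostically learning conjunctions to \emph{constant} accuracy. This problem is far beyond current algorithms, but we do not know how to derive its hardness from a standard cryptographic assumption. By Corollary~\ref{cor:kterm}, a $2^{n^{\Omega(1)}}$ lower bound for it would determine the exponent for $k$-term DNF up to a factor of $\log k$.

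\appendix

\section{Improving the Approximation Ratio}

Lemma~\ref{lem:features} shows that the amplified test is itself a conjunction. We can therefore give it to a noise-tolerant learner for conjunctions in place of a DNF learner.

\begin{theorem}\label{thm:self}
Let $p$ be a polynomial. Suppose that a polynomial-time algorithm, given samples from any distribution on $\zo^N\times\zo$ with $\opt\le\eta(N)$, outputs with probability at least $9/10$ a hypothesis of error at most $1/2-1/p(N)$. Then for every $\alpha\in(0,1]$ conjunctions have a $(1+\alpha)$-approximate agnostic learner with the following running time.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $\eta$ is a positive constant, the time is $n^{O(1/\alpha)}\cdot\poly(1/\eps,\log(1/\delta))$.
\item If $\eta(N)=\exp(-(\ln N)^{1-\xi})$ for a constant $\xi\in(0,1)$, the time is $\exp(\poly(\log n/\alpha))\cdot\poly(1/\eps,\log(1/\delta))$.
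\end{enumerate}
\end{theorem}

A polynomial-time learner with error $\beta\cdot\opt+\eps$ satisfies the assumption with $\eta=1/(4\beta)$, by taking $\eps=1/8$.

\begin{proof}
Suppose that $r$ and $L\ge1$ satisfy $r\ge6L/\alpha$ and $e^{-L}\le\eta(N)$, where $N=(2n)^r$. Then $\rho\ge e^{2L}$, so $2L/\rho\le e^{-L}$.

Let $\tau=\eps/2$, let $c$ witness $\Pi_{\alpha,\tau}$, and take $a,s$ from Lemma~\ref{lem:amplify}. Draw a uniform bit $b$ and one block $B$ of $M=sra$ samples from $P_b$. By Lemmas~\ref{lem:features} and~\ref{lem:amplify}, the distribution of $(\phi(B),b)$ has $\opt\le e^{-L}\le\eta(N)$. With probability at least $9/10$, the assumed algorithm returns $H$ such that $G=H\circ\phi$ has $\E_{P_1^M}[G]-\E_{P_0^M}[G]\ge2/p(N)$. Lemma~\ref{lem:hybrid} then gives a function with advantage at least $1/(p(N)M)$, again with probability at least $9/10$.

As in Proposition~\ref{prop:general}, we try all admissible $a$ and $s$ and apply Lemma~\ref{lem:agnostic}. The total time is $\poly(N,L,1/\eps,\log(1/\delta))$.

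It remains to choose the parameters. For (a), take $L=\max\{1,\ln(1/\eta)\}$ and $r=\lceil6L/\alpha\rceil$. For (b), take $r=\lceil(6\ln(2n)/\alpha)^{1/\xi}\rceil$ and $L=(r\ln(2n))^{1-\xi}$. Then $e^{-L}=\eta(N)$, and $6L/\alpha\le r^{1-\xi}\cdot6\ln(2n)/\alpha\le r$.
\end{proof}

\end{document}
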